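\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=(\roman*)}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\iu}{\mathrm i}
\newcommand{\ee}{\mathsf e}
\newcommand{\eo}{\mathbf e_1}
\newcommand{\pw}{\partial_\omega}
\newcommand{\pt}{\partial_\theta}
\newcommand{\dd}{\mathrm d}
\newcommand{\K}{\mathtt K}
\newcommand{\bV}{\mathbf V}
\newcommand{\cO}{\mathcal O}
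\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Imm}{Im}

\title{Global-in-Time Thin-Core Limit and Quasi-Periodic Leapfrogging of Any Number of Vortex Rings for the Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-2em}
\begin{abstract}
We prove that any number $N\ge2$ of coaxial vortex rings can leapfrog for all times in a three-dimensional ideal fluid. When the cores are thin, the positions of the rings are formally governed by a Hamiltonian system of point vortices in a shear flow. We show that, for most core sizes, every nondegenerate Diophantine maximal torus of this system is followed by an exact Euler solution made of $N$ rings with analytic boundaries. The solution is quasi-periodic in a uniformly translating frame and linearly stable under axisymmetric, volume-preserving deformations of the rings. Once the divergent translation speed is removed, its frequencies are exactly those of the limiting torus, so the thin-core limit is uniform on the whole time axis. For every $N$, the limiting motions covered by the result fill a set of positive measure.
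\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The problem and the main result}

We consider the incompressible Euler equations in $\R^3$ for axisymmetric flows without swirl. If $x_1$ is the coordinate along the axis, $r$ is the distance from it and $\varpi\,\mathbf e_\phi$ is the vorticity, they read
\begin{equation}\label{euler}
(\partial_t+\mathbf u\cdot\nabla)\frac{\varpi}{r}=0,\qquad \mathbf u=\operatorname{curl}(-\Delta)^{-1}(\varpi\,\mathbf e_\phi).
\end{equation}
Helmholtz \cite{Hel} predicted that two coaxial vortex rings can pass through each other again and again, a motion known as leapfrogging. The regime relevant to this phenomenon consists of $N$ rings of equal circulation, say $2\pi$, with cores of size $\eps\ll1$, mutual distances of order one, and radii close to
\[
R:=\sqrt{|\log\eps|}.
\]
After rescaling, these are rings of radius one at mutual distances of order $1/R$. In the frame moving along the axis with speed $R/2$, the positions $X_j\in\R^2$ of the cores, in the coordinates $(x_1,r-R)$, formally obey
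\begin{equation}\label{limit}
\dot X_j=\sum_{k\ne j}\frac{J(X_j-X_k)}{|X_j-X_k|^2}-\frac12X_{j,2}\,\eo,\qquad j=1,\dots,N,
\end{equation}
where $J$ is the rotation by $\pi/2$ and $\eo=(1,0)$.

D\'avila, del Pino, Musso and Wei \cite{DPMW} justified this system, for any $N$, on bounded time intervals. The first leapfrogging solutions valid for all times were found recently by Garc\'ia, Hassainia and Hmidi \cite{GHH}. They consist of two rings and are time-periodic in a translating frame. For $N\ge3$ the relative motion in \eqref{limit} has several degrees of freedom and its regular trajectories are quasi-periodic. To our knowledge, it has remained open whether three or more rings can leapfrog forever.

The purpose of this paper is to answer this question. We follow the principle used by Belloni \cite{Bel}, after Bambusi, Belloni and Giuliani \cite{BBG}, for the nonrelativistic limit of Klein--Gordon equations. One removes the divergent frequency by a symmetry, and then constructs an invariant torus of the full problem whose remaining frequencies are \emph{exactly} those of the limit. No phase drift can then occur. Here the speed $R/2$ takes the place of the rest energy, and axial translations take the place of gauge rotations.

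\bigskip

To state the results, note that \eqref{limit} has the form $\dot X_j=U_{0,j}(X)=J\nabla_jH_0(X)$, with
\[
H_0(X)=\sum_{j<k}\log|X_j-X_k|+\frac14\sum_jX_{j,2}^2 .
\]
The centre of the configuration moves uniformly and decouples from the other variables. We therefore work on the invariant symplectic subspace $\cM_N=\{\sum_jX_j=0\}$, of dimension $2d$, where $d:=N-1$. We write $\T=\R/2\pi\Z$ and $\pw=\omega\cdot\partial_\varphi$.

\begin{definition}\label{def:kol}
Let $U$ be a real analytic Hamiltonian vector field on an open subset of a symplectic vector space of dimension $2d$. A \emph{Kolmogorov torus} with frequency $\omega\in\R^d$ is a real analytic embedding $X$ of $\T^d$ such that:
\begin{enumerate}
\item $\pw X=U(X)$;
\item $|\omega\cdot\ell|\ge\gamma_0|\ell|^{-\tau}$ for some $\gamma_0,\tau>0$ and all $\ell\in\Z^d\setminus\{0\}$;
\item every analytic solution on $\T^d$ of $\pw y=U'(X)y$ is a linear combination of $\partial_1X,\dots,\partial_dX$.
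\end{enumerate}
\end{definition}

Condition (iii) is the usual twist condition, see Section~\ref{sec:kol}. The core of the $j$-th ring will have size $\eps_j:=\eps/\sqrt{\lambda_j}$, and $\lambda=(\lambda_1,\dots,\lambda_N)$ is our only parameter. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $N\ge2$ and let $X_0:\T^d\to\cM_N$ be a Kolmogorov torus of \eqref{limit} with frequency $\omega$. Let $\Xi\subset(0,\infty)^N$ be a compact set on which all the ratios $\lambda_j/\lambda_k$, $j\ne k$, are irrational. There exist $\eps_*,C>0$ such that for $0<\eps<\eps_*$ there is a compact set $\Xi_\eps\subset\Xi$ with
\[
|\Xi\setminus\Xi_\eps|\le\eps^6
\]
and the following property. For each $\lambda\in\Xi_\eps$ there are disjoint Jordan domains $\Omega_1(\varphi),\dots,\Omega_N(\varphi)\subset\R^2$ of diameter at most $C\eps$, whose boundaries are real analytic and depend analytically on $\varphi\in\T^d$, such that for every $\varphi_0\in\T^d$
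\begin{equation}\label{solution}
\varpi(t,x_1,r)=\frac rR\sum_{j=1}^N\frac{2}{\eps_j^2}\,\mathbf 1_{\Omega_j(\varphi_0+\omega t)}\Bigl(x_1-\frac R2t,\;r-R\Bigr)
\end{equation}
is a solution of \eqref{euler}. Each ring has circulation $2\pi$, and the map $\varphi\mapsto(\Omega_j(\varphi))_j$ is injective. With $X(t)=X_0(\varphi_0+\omega t)$,
\begin{equation}\label{uniform}
\sup_{t\in\R}\ \max_j\ \sup_{x\in\Omega_j(\varphi_0+\omega t)}|x-X_j(t)|\le C\,\frac{\log R}{R}.
\end{equation}
Moreover the solution is linearly stable.
\end{theorem}

Linear stability means the following. The contour dynamics, linearized at \eqref{solution} and restricted to axisymmetric deformations that preserve the volume of each ring, splits into harmonic oscillators and a block of dimension $2N$. The solutions of this block grow at most linearly in time, as they do on the torus $X_0$ itself.

The good set $\Xi_\eps$ changes with $\eps$. As in \cite{Bel}, a measure-theoretic argument allows us to keep the parameter fixed in the limit.

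\begin{theorem}[Thin-core limit for all times]\label{thm:limit}
For every $N\ge2$, the Kolmogorov tori of \eqref{limit} fill a subset of $\cM_N$ of positive measure. Let $X(t)$ be a solution lying on one of them, and let $\eps^{(n)}\to0$ be any sequence. For almost every $\lambda\in(0,\infty)^N$ there is a subsequence along which \eqref{euler} has solutions of the form \eqref{solution}, with this fixed $\lambda$, whose cores converge to $X_1(t),\dots,X_N(t)$ uniformly for $t\in\R$. If $\sum_n(\eps^{(n)})^6<\infty$, it suffices to discard finitely many terms of the sequence.
\end{theorem}

\begin{remark}
On the positive-measure family of tori constructed in Proposition~\ref{prop:tori}, every difference $X_j(t)-X_k(t)$ winds around the origin at a nonzero mean rate. By \eqref{uniform}, every ring then passes through every other ring infinitely many times. The set $\Xi$ can occupy an arbitrarily large fraction of any given cube, but exactly equal cores are not covered. We make no claim about nonlinear stability or about non-axisymmetric perturbations.
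\end{remark}

\subsection{Related literature}

Finite-dimensional models for coaxial rings go back to Dyson \cite{Dys}. Systems of the type \eqref{limit} were studied in \cite{MN}, and they also describe vortex rings of the Gross--Pitaevskii equation \cite{JS}. KAM theory was applied to a model of three rings in \cite{BK}, and to any number of planar point vortices by Khanin \cite{Kha}. These KAM results concern ordinary differential equations only.

For the Euler equations, thin travelling rings were constructed by Fraenkel \cite{Fra}. The motion of one concentrated ring was derived in \cite{BCM00}, and its global dynamics is described in \cite{GJZ}. For several rings, the results of \cite{DPMW,BCM25,DHLM} hold on bounded intervals of the rescaled time. The closest work to ours is \cite{GHH}, to which the existence of periodic leapfrogging pairs, the case $N=2$ above, is due. It builds on the desingularization of periodic planar vortex motions in \cite{HHM,HHR}. As pointed out in \cite{HHM}, a single time frequency allows one to avoid reducing the smoothing remainders of the linearized operator. With $N-1\ge2$ frequencies we reduce them, and the linear stability is a consequence of this.

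Quasi-periodic Euler flows are also known near Kirchhoff ellipses in the plane \cite{BHM}, under an external force \cite{BM}, and as superpositions of compactly supported steady flows that do not interact \cite{EPT}. A uniform-in-time inviscid limit along quasi-periodic solutions was proved in \cite{FM}.

Our scheme uses several established ideas. The slow directions are treated by the automatic reducibility of \cite{LGJV}, see also \cite{BB}. We correct the torus and its Floquet frame simultaneously, as in \cite{Mos,Eli,LV}. The matrices of Section~\ref{sec:matrices} are a simple variant of the T\"oplitz--Lipschitz and quasi-T\"oplitz classes of \cite{EK,BBP}, and the high modes are counted as in \cite{Pos96}. Starting the iteration from a refined approximate solution is also a feature of \cite{HHM,HHR}.

\subsection{Organization of the paper and outline of the proof}

In Section~\ref{sec:contour} we write \eqref{euler} as a contour equation. The boundaries are parametrized in such a way that fluid particles rotate uniformly in the parameter. The transport part of the linearized operator is then straight from the outset, and we can work with analytic functions.

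In Section~\ref{sec:tori} we continue $X_0$ to a torus of Dyson's model with the same frequency and with mean speed exactly $R/2$. We then construct solutions of the contour equation up to any power of $\eps$.

Section~\ref{sec:normal} deals with two difficulties caused by the curvature of the rings. First, vortex stretching makes the rotation frequency of a core proportional to the current radius of the ring. This frequency therefore oscillates in time with the very large amplitude $\eps^{-2}/R$, and the Kelvin frequencies of different rings may cross. When the ratios $\lambda_j/\lambda_k$ are irrational, crossings involve only high modes, whose coupling is smaller than any prescribed power of $\eps$. Hence we can first average the linearized operator to high order, and only afterwards remove the oscillating phases. This shrinks the analyticity strip to width $\eps^3$, but all the resulting losses are fixed powers of $\eps^{-1}$. Second, the logarithmic singularity of the Green function has a variable coefficient, so the remainders are of order zero and are not smoothing. We place them in an algebra of asymptotically T\"oplitz matrices.

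Sections~\ref{sec:hom}--\ref{sec:KAM} contain the homological equations, the measure estimates and the iteration. The two theorems are proved in Section~\ref{sec:results}.

\medskip
\noindent\textbf{Notation.} We set $x\wedge y=Jx\cdot y$ and $\ee(\theta)=(\cos\theta,\sin\theta)$. Products of complex vectors are bilinear. The mean over $\T^d$ is $\langle\cdot\rangle$. Holomorphic functions of $(\varphi,\theta,\lambda)$ are understood to be real for real arguments, so identities proved for real arguments extend to complex ones. Norms of functions are supremum norms. We write $\cO(\eps^m)$ for a quantity bounded by $C\eps^m|\log\eps|^C$, with $C$ independent of $\eps$ and $\lambda$. The operator $\cH$ is defined by $\cH e^{\iu n\theta}=\iu\sgn(n)e^{\iu n\theta}$.

\section{The contour equation and its Hamiltonian structure}\label{sec:contour}

\subsection{Canonical variables}

The axial and radial velocities are $\partial_r\Psi/r$ and $-\partial_{x_1}\Psi/r$, where (see e.g.\ \cite{GS})
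\[
\Psi=\frac1{2\pi}\int\sqrt{rr'}\,F\Bigl(\frac{(x_1-x_1')^2+(r-r')^2}{rr'}\Bigr)\varpi(x_1',r')\,dx_1'dr',\qquad F(s)=\int_0^\pi\frac{\cos\phi\,d\phi}{\sqrt{2-2\cos\phi+s}} .
\]
The function $F$ is the Legendre function $Q_{1/2}(1+s/2)$. Hence $F(s)=-\frac12F_1(s)\log s+F_2(s)$, with $F_1,F_2$ analytic at $0$ and $F_1(0)=1$. Put
\[
\kappa=\frac1R,\qquad x_2=\frac{r^2-R^2}{2R},\qquad x=(x_1,x_2),\qquad b(x)=\frac rR=\sqrt{1+2\kappa x_2}.
\]
Then $\varpi\,dx_1dr=(\varpi/b)\,dx$, and $\varpi/b$ is transported by the field $u=J\nabla\psi$, where
\[
\psi(x)=\frac1{2\pi}\int G_\kappa(x,y)\frac{\varpi}{b}(y)\,dy,\qquad G_\kappa(x,y)=-\sqrt{b(x)b(y)}\;F\Bigl(\frac{\kappa^2\Delta_\kappa(x,y)}{b(x)b(y)}\Bigr),
\]
\[
\Delta_\kappa(x,y)=(x_1-y_1)^2+\frac{4(x_2-y_2)^2}{(b(x)+b(y))^2}.
\]
The kernel is symmetric and invariant under translations along $\eo$. For bounded $x,y$ and small $\kappa$,
\begin{equation}\label{kernel}
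G_\kappa=\mathsf a_\kappa\bigl(\tfrac12\log\Delta_\kappa+\log\kappa\bigr)+\mathsf h_\kappa,\qquad \mathsf a_\kappa=1+\tfrac\kappa2(x_2+y_2)+O(\kappa^2),
\end{equation}
where $\mathsf a_\kappa,\mathsf h_\kappa$ are analytic in $(\kappa,x,y)$ and $\mathsf h_0$ is constant.

To a configuration $z=(z_1,\dots,z_N)\in\R^{2N}$ we attach
\[
b_j=b(z_j),\qquad M_j=\diag(b_j^{-1/2},b_j^{1/2}),\qquad \eta_j=\kappa\eps_jb_j^{-3/2},
\]
and we write $M=\bigoplus_jM_j$. The number $\eta_j$ is the ratio between the radius of the core and that of the ring. Direct substitution gives
\begin{equation}\label{scaling}
G_\kappa(z_j+\eps_jM_jx,\;z_j+\eps_jM_jy)=b_j\,G_{\eta_j}(x,y).
\end{equation}

\subsection{The invariance equation}

We take $\varpi/b=\sum_j2\eps_j^{-2}\mathbf 1_{P_j}$, so that
\[
\psi(x)=\sum_k\frac1{\pi\eps_k^2}\int_{P_k}G_\kappa(x,y)\,dy .
\]
Let $P_j(\varphi)$ be bounded by the positively oriented curve $\theta\mapsto Z_j(\varphi,\theta)$. We call $Z$ \emph{normalized} if $|P_j(\varphi)|=\pi\eps_j^2$ for all $j$ and $\varphi$. Given functions $\nu_j(\varphi)$, set
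\begin{equation}\label{E}
E_j(Z,\nu)=v\,\eo+D_jZ_j-u(Z_j),\qquad D_j=\pw+\nu_j\pt,\qquad v=\frac R2 .
\end{equation}
If $E=0$, the curves $vt\,\eo+Z_j(\varphi_0+\omega t,\theta(t))$ with $\dot\theta=\nu_j$ are particle trajectories. The patches $vt\,\eo+P_j(\varphi_0+\omega t)$ are then transported by the flow, and they define a solution of \eqref{euler}.

For a vector field $\xi=(\xi_j)$ along the curves, its normal component is $\xi^\flat_j=\eps_j^{-1}\xi_j\wedge\pt Z_j$. We define
\begin{equation}\label{L}
(\cL\rho)_j=D_j\rho_j+\pt\sum_k\frac1{\pi\eps_j\eps_k}\int_\T G_\kappa\bigl(Z_j(\varphi,\theta),Z_k(\varphi,\theta')\bigr)\rho_k(\varphi,\theta')\,d\theta' .
\end{equation}
On functions with zero mean in $\theta$, and on $\C^{2N}$, we use the symplectic forms
\[
\sigma(\rho,\rho')=\frac1\pi\sum_j\int_\T(\pt^{-1}\rho_j)\,\rho_j'\,d\theta,\qquad \sigma_0(y,y')=\sum_jy_j\wedge y_j' .
\]
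An operator $B$ is \emph{Hamiltonian} if $\sigma(B\rho,\rho')+\sigma(\rho,B\rho')=0$. Since $G_\kappa$ is symmetric, $\cL-\pw$ is Hamiltonian. We identify $y\in\C^{2N}$ with the function $(y_j\cdot\ee)_j$. Under this identification $\sigma$ restricts to $\sigma_0$, and $\Pi\rho=\frac1\pi\int_\T\rho\,\ee\,d\theta$ is the projection on the modes $\pm1$.

Finally, let $\partial_a=\partial_{\varphi_a}$ for $a\le d$, and use the convention $\partial_NZ_j=\eo$, $\partial_NE=0$. Set $\bV_a=(\partial_aZ)^\flat$ and $\bV=(\bV_1,\dots,\bV_N)$. We denote by $E'$ the differential of $E$ with respect to $(Z,\nu)$.

\begin{lemma}\label{lem:identities}
For scalar functions $\alpha_j(\varphi,\theta)$ and any variation $(\xi,\nu')$ we have, for each $j$,
\begin{align}
E'[\alpha\,\pt Z,\nu']&=(D\alpha+\nu')\,\pt Z+\alpha\,\pt E,\label{I1}\\
E'[\xi,\nu']^\flat&=\cL\xi^\flat+\eps_j^{-1}\pt E\wedge\xi,\label{I2}\\
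\cL\bV_a&=(\partial_aE)^\flat-\eps_j^{-1}\pt E\wedge\partial_aZ .\label{I3}
\end{align}
If $Z$ is normalized, then $\bV_a$ and $E^\flat$ have zero mean in $\theta$, and
\begin{equation}\label{I4}
\langle\sigma(\bV_a,\bV_{a'})\rangle=0,\qquad\langle\sigma(\bV_a,E^\flat)\rangle=0,\qquad 1\le a,a'\le N.
\end{equation}
\end{lemma}

\begin{proof}
A tangential variation does not move the patches, so it changes $u(Z)$ by $\alpha\,\pt(u(Z))$. This gives \eqref{I1}.

Since $u\wedge\xi=-\nabla\psi\cdot\xi$, we have
\begin{equation}\label{normal}
E\wedge\pt Z=(v\eo+\pw Z)\wedge\pt Z+\pt\bigl(\psi(Z)\bigr).
\end{equation}
The first term on the right equals $(v\eo+DZ)\wedge\pt Z$, and its variation is
\[
D(\xi\wedge\pt Z)+\pt\bigl((v\eo+DZ)\wedge\xi\bigr).
\]
The function $\psi$ is $C^1$, and its variation at a fixed point is a single-layer potential, which is continuous across the curves. Thus the variation of $\psi(Z_j)$ is
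\[
-u(Z_j)\wedge\xi_j+\sum_k\frac1{\pi\eps_k}\int_\T G_\kappa(Z_j,Z_k(\theta'))\,\xi_k^\flat(\theta')\,d\theta'.
\]
Adding up, $E'\wedge\pt Z+E\wedge\pt\xi=\eps_j\cL\xi^\flat+\pt(E\wedge\xi)$, which is \eqref{I2}. Identity \eqref{I3} follows from the invariance of \eqref{E} under translations of $\varphi$ and of $x_1$.

Let $Z$ be normalized. Then $\eps_j\int\bV_{a,j}\,d\theta=\partial_a|P_j|=0$. By \eqref{normal},
\begin{equation}\label{Eflat}
E^\flat=v\bV_N+\sum_{a\le d}\omega_a\bV_a+\eps_j^{-1}\pt\bigl(\psi(Z_j)\bigr),
\end{equation}
so $E^\flat$ has zero mean as well.

For $a\le d$, $\sigma(\bV_N,\bV_a)=\partial_a\sum_j(\pi\eps_j^2)^{-1}\int_{P_j}x_2\,dx$ has zero average. For $a\ne a'$ in $\{1,\dots,d\}$, fix one curve $Z=(Z^1,Z^2)$ and consider the form $\Theta=Z^1dZ^2$ on the three-torus with coordinates $(\varphi_a,\varphi_{a'},\theta)$. It satisfies $\Theta\wedge d\Theta=0$. The $\theta$-mean of its $d\theta$-component is the constant $|P|/2\pi$. Subtracting a closed form, we obtain a form $\tilde\Theta=f\,d\varphi_a+f'\,d\varphi_{a'}$ with $d\tilde\Theta=d\Theta$. Hence $\pt f=-\partial_aZ\wedge\pt Z$ and $\pt f'=-\partial_{a'}Z\wedge\pt Z$. By Stokes' theorem,
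\[
0=\int\tilde\Theta\wedge d\tilde\Theta=-2\int f\,\pt f' .
\]
This proves the first identity in \eqref{I4}.

The pairing of $\bV_a$ with the last term of \eqref{Eflat} is $-\partial_a\mathcal E$, where $\mathcal E=\frac12\sum_j(\pi\eps_j^2)^{-1}\int_{P_j}\psi$ is, up to a constant factor, the energy. It has zero average for $a\le d$, and it vanishes for $a=N$ by translation invariance. This proves the second identity.
\end{proof}

\subsection{The thin-core approximation}

We write
\begin{equation}\label{ansatz}
Z_j(\varphi,\theta)=z_j(\varphi)+\eps_jM_j(\varphi)\,w_j(\varphi,\theta).
\end{equation}
By \eqref{scaling} and $\det M_j=1$, the velocity induced by the $j$-th patch on its own boundary is $\eps_j^{-1}b_jM_j\cF_{\eta_j}(w_j)$, where
\[
\cF_\eta(w)(\theta)=\frac1\pi\int_{\operatorname{int}w}J\nabla_xG_\eta(w(\theta),y)\,dy .
\]

\begin{lemma}\label{lem:analytic}
There is $c_0>0$ with the following property. Let $s\le2$, $|\Imm\alpha|\le1$ and $|\eta|<c_0$. Let $w$ range over the functions holomorphic in $|\Imm\theta|<s$ such that $w-\ee(\cdot+\alpha)$ and its derivative are bounded by $c_0$. Then
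\begin{align}
\cF_\eta(w)&=\cF^1(w,\eta)+\eta\log\eta\;\cF^2(w,\eta),\label{F}\\
G_\eta(w(\theta),w(\theta'))&=\mathsf a\,\bigl(\log|2\sin\tfrac{\theta-\theta'}2|+\log\eta\bigr)+\mathsf k,\label{selfkernel}
\end{align}
where $\cF^1,\cF^2,\mathsf a,\mathsf k$ are bounded and holomorphic in $(w,\eta)$ and in the angles $\theta,\theta'$ of the strip. At $(w,\eta)=(\ee,0)$ we have $\cF^1=J\ee$, $\cF^2=-\frac12\eo$, $\mathsf a=1$, and $\mathsf k$ is constant. The Taylor coefficients of the four maps at this point send trigonometric polynomials to trigonometric polynomials, with degree bounded in terms of the original degree and of the order.
\end{lemma}

\begin{proof}
For $|\operatorname{Re}(\theta'-\theta)|\le\pi$, the normalized chord satisfies
\[
\mathsf c:=\frac{w(\theta')-w(\theta)}{2\sin\frac{\theta'-\theta}2}=J\ee\bigl(\tfrac{\theta+\theta'}2+\alpha\bigr)+O(c_0).
\]
Let $x=w(\theta)$ and $y=x+t(w(\theta')-x)$, with $0\le t\le1$. Then
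\[
\Delta_\eta(x,y)=4t^2\sin^2\tfrac{\theta'-\theta}2\;Q,
\]
where $Q=1+O(c_0)$ is holomorphic and periodic in both angles. Taking $t=1$ in \eqref{kernel} gives \eqref{selfkernel}.

Next, Stokes' theorem gives the cone formula
\[
\int_{\operatorname{int}w}f(y)\,dy=\int_{-\pi}^{\pi}\!\int_0^1f(y)\;t\,(w(\theta')-x)\wedge\pt w(\theta')\,dt\,d\vartheta,\qquad\theta'=\theta+\vartheta .
\]
Take $f=J\nabla_xG_\eta(x,\cdot)$. Apart from logarithms, its singularity is $O(1/|t\sin\frac\vartheta2|)$, and it is cancelled by the Jacobian. The integrand is therefore bounded, and holomorphic in $(\theta,w,\eta)$ for fixed real $t,\vartheta$. The factor $\log\eta$ multiplies $J\nabla_x\mathsf a_\eta=-\frac\eta2\eo+O(\eta^2)$. This proves \eqref{F} and gives the value of $\cF^2$. The value of $\cF^1$ is the velocity of the Rankine vortex.

Finally, $Q=1$ at $(\ee,0)$. Hence the Taylor coefficients of $Q^{-1}$ and $\log Q$ are polynomials in $w(\theta)$, $w(\theta')$ and the squares of the components of $\mathsf c$. The last assertion follows.
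\end{proof}

The velocity induced by the other patches is holomorphic in $(z,w)$, by the cone formula with vertex $0$. Its Taylor coefficients in $\eps$ are again polynomial.

Let $\cT=\pt-\cF_0'(\ee)$. Applying \eqref{I1} and \eqref{I2} to the planar Rankine vortex, and using
\begin{equation}\label{logsin}
\log|2\sin\tfrac\vartheta2|=-\sum_{n\ne0}\frac{e^{\iu n\vartheta}}{2|n|},
\end{equation}
we get
\begin{equation}\label{T}
(\cT\xi)\cdot\ee=(\pt-\cH)(\xi\cdot\ee),\qquad \cT(\alpha J\ee)=(\pt\alpha)\,J\ee .
\end{equation}
The projection $\cP f:=\Pi(f\cdot\ee)$ fixes constant vectors, and it annihilates $J\ee$ and the range of $\cT$. By the symmetry $x_1\mapsto-x_1$ we can write
\[
\partial_\eta\cF^1(\ee,0)=\tfrac12c_K\eo+f_*,\qquad\cP f_*=0,
\]
with an absolute constant $c_K$ whose value is not needed. We define \emph{Dyson's vector field}, in the moving frame, by
\begin{equation}\label{dyson}
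U_j(z)=\sum_{k\ne j}J\nabla_xG_\kappa(z_j,z_k)+\Bigl(\frac{\kappa}{2b_j}(c_K-\log\eta_j)-v\Bigr)\eo .
\end{equation}

From here to the end of Section~\ref{sec:averaging}, functions are holomorphic on the \emph{wide domain}
\[
|\Imm\varphi|<a_*,\qquad|\Imm\theta|<2,\qquad\dist(\lambda,\Xi)<\kappa^{1/2},
\]
where $a_*$ is small and depends on $X_0$. We use finitely many Cauchy estimates. Each of them shrinks the two strips by an arbitrarily small fixed amount, which we do not record, and at least half of each width is left at the end. A family of functions is \emph{almost polynomial} if, for every $m$, it equals a trigonometric polynomial in $\theta$ of degree independent of $\eps$ and $\lambda$, plus $\cO(\eps^m)$.

\begin{lemma}\label{lem:expansion}
Let $z$ lie in a small fixed neighbourhood of $X_0$, and let
\begin{equation}\label{hats}
w_j=\ee+\eps_j\hat w_j,\qquad\nu_j=\eps_j^{-2}b_j(1+\eps_j\hat\nu_j),\qquad\hat w,\hat\nu=\cO(1).
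\end{equation}
Then
\begin{equation}\label{Eexp}
E_j=\pw z_j-U_j(z)+b_jM_j\bigl(\cT\hat w_j+\hat\nu_jJ\ee-\kappa b_j^{-3/2}f_*\bigr)+\cO(\eps).
\end{equation}
In particular,
\begin{equation}\label{xexp}
\mathsf x_j:=M_j\cP(M_j^{-1}E_j)=\pw z_j-U_j(z)+\cO(\eps).
\end{equation}
Both remainders have differential $\cO(\eps)$ with respect to $(z,\hat w,\hat\nu)$. If $\hat w$ is a trigonometric polynomial of bounded degree, then $E$ is almost polynomial.
\end{lemma}

\begin{proof}
We have
\[
E_j=v\eo+\pw z_j+\eps_j\pw(M_jw_j)+\eps_j^{-1}b_jM_j\bigl((1+\eps_j\hat\nu_j)\pt w_j-\cF_{\eta_j}(w_j)\bigr)-u_j^{\rm ext}.
\]
The velocity due to the other patches is $u_j^{\rm ext}=\sum_{k\ne j}J\nabla_xG_\kappa(z_j,z_k)+\cO(\eps)$. By Lemma~\ref{lem:analytic},
\[
\cF_{\eta_j}(w_j)=J\ee+\eps_j\cF_0'(\ee)\hat w_j+\eta_j\bigl(f_*+\tfrac12(c_K-\log\eta_j)\eo\bigr)+\cO(\eps^2).
\]
This gives \eqref{Eexp} and \eqref{xexp}. The remainders are holomorphic in $(z,\hat w,\hat\nu)$, so Cauchy's estimate bounds their differentials. The last assertion follows by expanding to higher order.
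\end{proof}

\section{The unperturbed tori}\label{sec:tori}

\subsection{Kolmogorov tori and their linearized equation}\label{sec:kol}

Near a torus satisfying (i) and (ii) of Definition~\ref{def:kol}, there are analytic symplectic coordinates in which the Hamiltonian is $\mathrm{const}+\omega\cdot I+\frac12\mathsf Q(\varphi)I\cdot I+O(|I|^3)$. The linearized equation becomes
\begin{equation}\label{kolin}
\pw y_1=\mathsf Q(\varphi)y_2,\qquad\pw y_2=0 .
\end{equation}
Thus (iii) is equivalent to Kolmogorov's condition $\det\langle\mathsf Q\rangle\ne0$. We use the following classical result. See \cite{Kol,Mos,Chi} for (i), and \cite{Pos82,EFK} for (ii).

\begin{theorem}\label{thm:kol}
Let $h(x;\mathsf p)$ be a Hamiltonian which is real analytic in $x$ and in a finite-dimensional parameter $\mathsf p$ near $0$. Let $X$ be a Kolmogorov torus of $h(\cdot;0)$ with frequency $\omega$.
\begin{enumerate}
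\item For small $\mathsf p$, $h(\cdot;\mathsf p)$ has a Kolmogorov torus $X(\cdot;\mathsf p)$ with the same frequency. It is real analytic in $(\varphi,\mathsf p)$, and $X(\cdot;0)=X$.
\item The Kolmogorov tori of $h(\cdot;0)$ which are close to $X$ fill a set of positive measure.
\end{enumerate}
\end{theorem}

We regard $X_0$ as a map into $\R^{2N}$ and set
\[
A_*=-U_0'(X_0),\qquad Y_*=\bigl(\partial_1X_0,\dots,\partial_dX_0,(\eo,\dots,\eo)\bigr).
\]
The matrix $Y_*$ has rank $N$. It satisfies $(\pw+A_*)Y_*=0$, and $\langle\sigma_0(Y_*,Y_*)\rangle=0$ by integration by parts. The centre $c$ of a configuration obeys $\dot c_1=-c_2/2$, $\dot c_2=0$, independently of the other variables. Together with Definition~\ref{def:kol}(iii), this shows that the columns of $Y_*$ span the kernel of $\pw+A_*$.

\begin{lemma}\label{lem:slow}
There are $c_*,C>0$ such that the following holds for $0<\varsigma<a\le a_*$. Let $A(\varphi)$ be a Hamiltonian $2N\times2N$ matrix and $Y(\varphi)$ a $2N\times N$ matrix, holomorphic in $|\Imm\varphi|<a$. Assume that
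\begin{equation}\label{close}
\|A-A_*\|+\|Y-Y_*\|+\|\pw(Y-Y_*)\|\le c_*,
\end{equation}
and put $\beta=\|(\pw+A)Y\|+|\langle\sigma_0(Y,Y)\rangle|$. Below, the norms on the left are taken on the strip of width $a-\varsigma$.
\begin{enumerate}
\item For every $f$ there is $y$ with $\|y\|\le C\varsigma^{-C}\|f\|$ and
\[
\|(\pw+A)y-f\|\le C\varsigma^{-C}\bigl(\beta\|f\|+|\langle\sigma_0(Y,f)\rangle|\bigr).
\]
\item Let $0<\gamma\le1$ and $|\omega\cdot\ell+\mu|\ge\gamma$ for $|\ell|\le\K$. For every $f$ there is $y$ with $\|y\|\le C\varsigma^{-C}\gamma^{-2}\|f\|$ and
\[
\|(\pw+\iu\mu+A)y-f\|\le C\varsigma^{-C}\gamma^{-2}\bigl(\beta+e^{-\K\varsigma/8}\bigr)\|f\| .
\]
\item If $\beta=0$, the solutions of $\dot y+A(\varphi_0+\omega t)y=0$ grow at most linearly in $t$.
\end{enumerate}
The solutions in (i) and (ii) are linear in $f$ and holomorphic in the data, and their construction commutes with complex conjugation.
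\end{lemma}

\begin{proof}
Let $\mathsf D=\pw+A$. Since $A$ is Hamiltonian,
\[
\pw\sigma_0(y,y')=\sigma_0(\mathsf Dy,y')+\sigma_0(y,\mathsf Dy').
\]
By the Diophantine condition, this implies $\|\sigma_0(Y,Y)\|\le C\varsigma^{-C}\beta$. In particular $\sigma_0(Y_*,Y_*)=0$.

Set $W=JY(Y^tY)^{-1}$, where $J$ acts on each of the $N$ components, so that $\sigma_0(Y,W)=I$. The matrix $P=(Y,W)$ is symplectic when $Y=Y_*$. Hence $P^{\pm1}$ is bounded under \eqref{close}. Write $\mathsf DW=YT+WT'$. Differentiating $\sigma_0(Y,W)=I$ gives $T'=-\sigma_0(\mathsf DY,W)-\sigma_0(Y,Y)T$. Therefore
\begin{equation}\label{triangular}
P^{-1}\mathsf DP=\pw+\begin{pmatrix}0&T(\varphi)\\0&0\end{pmatrix}+O(\varsigma^{-C}\beta).
\end{equation}
For $(A_*,Y_*)$ there is no error term. Since $Y_*$ spans the kernel, $\langle T\rangle$ is invertible in that case. The matrix $T$ depends continuously on $(A,Y,\pw Y)$, so $\langle T\rangle^{-1}$ remains bounded under \eqref{close}.

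Write $f=Yf_1+Wf_2$ and $y=Yy_1+Wy_2$. Then $f_2=\sigma_0(Y,f)-\sigma_0(Y,Y)f_1$. For (i), solve $\pw y_2=f_2-\langle f_2\rangle$, choose $\langle y_2\rangle$ so that $\langle Ty_2\rangle=\langle f_1\rangle$, and solve $\pw y_1=f_1-Ty_2$ with $\langle y_1\rangle=0$. For (ii), solve $(\pw+\iu\mu)y_2=f_2$ and then $(\pw+\iu\mu)y_1=f_1-Ty_2$, keeping only the modes $|\ell|\le\K$ of the right-hand sides. The estimates follow from \eqref{triangular}, and so does (iii).
\end{proof}

\subsection{Matching of the frequencies in Dyson's model}

\begin{lemma}\label{lem:dyson}
For small $\eps$ there is a map $X_\eps(\varphi;\lambda)$, holomorphic on the wide domain, such that
\[
\pw X_\eps=U(X_\eps),\qquad\|X_\eps-X_0\|+\|U'(X_\eps)-U_0'(X_0)\|\le C\kappa|\log\kappa| .
\]
\end{lemma}

\begin{proof}
The coefficient of $\eo$ in \eqref{dyson} depends on $z$ only through $z_{j,2}$. Hence $U$ is Hamiltonian, and its Hamiltonian is invariant under axial translations. Since $|\log\eps|=\kappa^{-2}$ and $v=1/(2\kappa)$, that coefficient equals
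\[
\frac{b_j^{-1}-1}{2\kappa}+\frac{\kappa}{2b_j}\Bigl(c_K-\log\kappa+\tfrac12\log\lambda_j+\tfrac32\log b_j\Bigr).
\]
By this formula and \eqref{kernel}, the Hamiltonian is, up to an additive constant, an analytic function of $z$ and of
\[
\mathsf p=(\kappa,\;\kappa\log\kappa,\;\kappa\log\lambda_1,\dots,\kappa\log\lambda_N).
\]
It equals $H_0$ at $\mathsf p=0$.

Write $z=z'+(c,\dots,c)$ with $z'\in\cM_N$. The coordinate $c_2$ is conserved. Theorem~\ref{thm:kol}(i), with parameters $(\mathsf p,c_2)$, gives a torus for $z'$ with frequency $\omega$. The mean of $\dot c_1$ on this torus is analytic in $(\mathsf p,c_2)$, and it equals $-c_2/2$ at $\mathsf p=0$. By the implicit function theorem it vanishes for some analytic $c_2(\mathsf p)=O(|\mathsf p|)$. The equation for $c_1$ then has an analytic solution $c_1(\varphi)=O(|\mathsf p|)$.
\end{proof}

Let $Y_\eps$ be defined from $X_\eps$ as $Y_*$ is from $X_0$. Lemma~\ref{lem:slow} applies to $(-U'(X_\eps),Y_\eps)$ with $\beta=0$.

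\subsection{Approximate solutions to every order}

\begin{proposition}\label{prop:approx}
For every $m\ge0$ and small $\eps$, there is a normalized pair $(Z,\nu)$ of the form \eqref{ansatz}, \eqref{hats} such that $z=X_\eps+\cO(\eps)$, $\hat w$ is a trigonometric polynomial of bounded degree, and $E=\cO(\eps^m)$.
\end{proposition}

\begin{proof}
For $m=0$ take $z=X_\eps$, $\hat w=0$, $\hat\nu=0$. Given a pair of order $m$, we construct one of order $m+1$. We shall use that, for any such pair,
\begin{equation}\label{flatapprox}
\xi^\flat_j=(M_j^{-1}\xi_j)\cdot\ee+\cO(\eps)\|\xi\|,\qquad\bV=M^{-1}Y_\eps+\cO(\eps).
\end{equation}

\smallskip\noindent\emph{Correction of the centres.} We first arrange that $\mathsf x=\cO(\eps^{m+1})$. For $m=0$ this already holds by \eqref{xexp}. Let $m\ge1$. By \eqref{I4} and \eqref{flatapprox}, and since $M$ is symplectic,
\[
\langle\sigma_0(Y_\eps,\mathsf x)\rangle=\cO(\eps^{m+1}).
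\]
Lemma~\ref{lem:slow}(i) gives $y=\cO(\eps^m)$ with $\pw y-U'(X_\eps)y=-\mathsf x+\cO(\eps^{m+1})$. Replace $z$ by $z+y$, keeping $\hat w$ and $\hat\nu$. The areas do not change. By Lemma~\ref{lem:expansion} we still have $E=\cO(\eps^m)$, and now
\[
\mathsf x=\cO(\eps^{m+1})+\cO(\eps^{2m})=\cO(\eps^{m+1}).
\]

\smallskip\noindent\emph{Correction of the shapes.} Let $f=b_j^{-1}M_j^{-1}E_j$. The modes $\pm1$ of $f\cdot\ee$ are $\cO(\eps^{m+1})$ by the previous step. So is the mode $0$, by \eqref{flatapprox} and because $E^\flat$ has zero mean. Since $E$ is almost polynomial, $f=\tilde f+\cO(\eps^{m+1})$, where $\tilde f$ is a trigonometric polynomial of bounded degree and $\tilde f\cdot\ee$ has no modes $0,\pm1$.

Put $\xi_1=-(\pt-\cH)^{-1}(\tilde f\cdot\ee)$. By \eqref{T}, $\tilde f+\cT(\xi_1\ee)=f'J\ee$ for a scalar function $f'$. Solve $\pt\xi_2+\nu'=-f'$, with $\nu'$ independent of $\theta$. Then $\xi=\xi_1\ee+\xi_2J\ee$ satisfies $\cT\xi+\nu'J\ee=-\tilde f$, and $\xi,\nu'=\cO(\eps^m)$. Adding $(\xi,\nu')$ to $(\hat w_j,\hat\nu_j)$ gives $E=\cO(\eps^{m+1})$, by Lemma~\ref{lem:expansion}.

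Since $\xi_1$ has zero mean, the area enclosed by $w_j$ becomes $\pi+\cO(\eps^{m+2})$. We restore it by a dilation of $w_j$ depending on $\varphi$. This changes $\hat w_j$, and hence $E$, by $\cO(\eps^{m+1})$.
\end{proof}

\section{Block normal forms}\label{sec:normal}

\subsection{An algebra of matrices}\label{sec:matrices}

We index the Fourier modes in $\theta$ by pairs $p=(j,n)$ and $q=(k,n')$, with $n,n'\ne0$, and we write
\[
|p|=|n|,\qquad -p=(j,-n),\qquad\bar n=n-\sgn n .
\]
The $2N$ modes with $|p|=1$ are \emph{slow}, and the others are \emph{fast}. The index set is a union of $2N$ \emph{rays}, on each of which $j$ and $\sgn n$ are fixed. We use the metric
\[
\dd(p,q)=\begin{cases}|n-n'|&\text{if $p,q$ lie on the same ray},\\|n|+|n'|&\text{otherwise}.\end{cases}
\]
Let $p^l$ be the index obtained by moving $p$ outwards along its ray by $l\ge0$ steps. Put $\mathsf u_i(p,q)=e^{-s\,\dd(p,q)}(1+\dd(p,q))^{-i}$. For a matrix $B$, we define $|B|_s$ as the least constant $c$ such that, for all $p,q,l$,
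\begin{equation}\label{norm}
|B_{pq}|\le c\,\mathsf u_3(p,q),\qquad|B_{p^lq^l}-B_{pq}|\le c\,\frac{\mathsf u_2(p,q)}{|p|}.
\end{equation}
If $B$ depends on $(\varphi,\lambda)$, we take the supremum over these variables. The second bound in \eqref{norm} follows from the first, with a factor $2$ when $p,q$ lie on different rays, and with a factor $2|p|$ in general. The following lemma is proved in the Appendix.

\begin{lemma}\label{lem:algebra}
Let $0<\varsigma<s\le2$.
\begin{enumerate}
\item We have $|BB'|_s\le C|B|_s|B'|_s$. Moreover $\|B\rho\|_{s-\varsigma}\le C\varsigma^{-C}|B|_s\|\rho\|_s$, where $\|\cdot\|_s$ is the supremum on $|\Imm\theta|<s$.
\item Let $c_{pq}$ satisfy $c_{p^lq^l}=c_{pq}$ whenever $p,q$ lie on the same ray. For $0\le s'\le s$,
\[
|(c_{pq}B_{pq})|_{s'}\le2|B|_s\,\sup_{p,q}|c_{pq}|e^{-(s-s')\dd(p,q)} .
\]
\item Let $\mathsf a,\mathsf k$ be bounded and holomorphic for $|\Imm\theta|,|\Imm\theta'|<s$. The operators
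\[
\rho_j\mapsto\pt\int_\T\mathsf a\log|2\sin\tfrac{\theta-\theta'}2|\,\rho_j\,d\theta',\qquad\rho_k\mapsto\pt\int_\T\mathsf k\,\rho_k\,d\theta',
\]
with values in the $j$-th component, have norms $|\cdot|_{s-\varsigma}$ at most $C\varsigma^{-C}\|\mathsf a\|$ and $C\varsigma^{-C}\|\mathsf k\|$. If the kernels are trigonometric polynomials of degree $L$, the entries vanish for $\dd(p,q)>2L$.
\end{enumerate}
\end{lemma}

A matrix is Hamiltonian if and only if it is fixed by the involution
\begin{equation}\label{involution}
B^\dagger_{pq}=-\frac n{n'}\,B_{-q,-p}.
\end{equation}
Exponentials of Hamiltonian matrices preserve $\sigma$. All our matrices represent real operators for real $(\varphi,\lambda)$. In particular, if $\diag(\iu\mu_p)$ is Hamiltonian, then $\mu_{-p}=-\mu_p$ and $\mu_p$ is real for real arguments.

We write $\cD_\nu=\diag(\iu\nu_j\bar n)$, so that $\nu\pt=\cD_\nu+\nu\cH$. A \emph{block normal form} is a Hamiltonian operator
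\begin{equation}\label{NF}
\cN=A(\varphi)\oplus\diag(\iu\mu_p)_{p\text{ fast}},\qquad\mu_p=\nu_j\bar n+g_p,
\end{equation}
where $A$ acts on the slow modes. The norm of $g$ is that of the matrix $0\oplus\diag(g_p)$.

\subsection{Averaging over the rotation of the cores}\label{sec:averaging}

\begin{proposition}\label{prop:averaging}
Let $(Z,\nu)$ be given by Proposition~\ref{prop:approx} with $m\ge2$. There are a symplectic matrix $\Phi=I+\cO(\eps)$ and a block normal form $\cN$, with $g=g(\varphi)=\cO(\eps^{-1})$, such that
\begin{equation}\label{averaged}
\Phi^{-1}\cL\Phi=\partial_\omega+\cN+\cO(\eps^m).
\end{equation}
With $Y=\Pi\Phi^{-1}\bV$, we have $A=A_*+o(1)$ and $Y=Y_*+o(1)$ as $\eps\to0$.
\end{proposition}

\begin{proof}
We call a family of matrices \emph{almost banded} if, for every $m'$, there is $L$ such that its part with $\dd(p,q)>L$ is $\cO(\eps^{m'})$. This property is preserved by products, by $\pw$, and by exponentials of $\cO(\eps)$ matrices.

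By \eqref{scaling} and \eqref{selfkernel}, the kernel in \eqref{L} with $k=j$ is
\[
\frac{b_j}{\pi\eps_j^2}\Bigl((1+\cO(\eps))\log|2\sin\tfrac{\theta-\theta'}2|+\mathrm{const}+\cO(\eps)\Bigr).
\]
For $k\ne j$ it is $\mathrm{const}+\cO(\eps^{-1})$. Here the constants are independent of $\theta,\theta'$, so they are annihilated by $\pt$. By \eqref{logsin}, the leading logarithm contributes $-\eps_j^{-2}b_j\cH$, which cancels $\nu_j\cH$ up to $\cO(\eps^{-1})$. By Lemmas~\ref{lem:analytic} and \ref{lem:algebra}(iii),
\[
\cL=\pw+\cD_\nu+\cR,\qquad\cR=\cO(\eps^{-1})\ \text{almost banded}.
\]

\smallskip\noindent\emph{One averaging step.} Call an entry \emph{resonant} if it is diagonal or if both its indices are slow. Suppose that $\cL$ has been conjugated to $\pw+\cD_\nu+B+\cR$, where $B=\cO(\eps^{-1})$ has only resonant entries and $\cR=\cO(\eps^i)$, $i\ge-1$, is almost banded. Choose $L$ such that the part of $\cR$ with $\dd(p,q)>L$ is $\cO(\eps^{i+1})$.

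For nonresonant entries with $\dd(p,q)\le L$ we have
\begin{equation}\label{gap}
|\nu_j\bar n-\nu_k\bar n'|\ge c\,\eps^{-2}
\end{equation}
when $\eps$ is small. To see this, note that $\eps^2\nu_j=\lambda_j+O(\kappa)$. If $j=k$, then $\bar n\ne\bar n'$. If $j\ne k$, then $|n|+|n'|\le L$ and $(\bar n,\bar n')\ne(0,0)$, and each of the finitely many functions $\lambda_j\bar n-\lambda_k\bar n'$ is nonzero on the compact set $\Xi$.

For these entries put
\[
S_{pq}=-\frac{\cR_{pq}}{\iu(\nu_j\bar n-\nu_k\bar n')},
\]
and let the other entries of $S$ vanish. On a single ray the divisor is $\nu_j(n-n')$, so Lemma~\ref{lem:algebra}(ii) gives $S=\cO(\eps^{i+2})$. By \eqref{involution}, $S$ is Hamiltonian.

Conjugation by $e^S$ removes the selected entries, and we add the resonant entries of $\cR$ to $B$. The new remainder consists of the entries with $\dd(p,q)>L$, of terms containing $\pw S$ or $[B,S]$, and of products of $S$ with matrices of size $\cO(\eps^i)$. It is almost banded and $\cO(\eps^{i+1})$. After $m+1$ steps we obtain \eqref{averaged}.

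\smallskip\noindent\emph{Identification of the slow block.} Since $M=I+O(\kappa)$, the assertion on $Y$ follows from \eqref{flatapprox} and Lemma~\ref{lem:dyson}.

To identify $A$, vary $z$ in a constant direction $y\in\R^{2N}$, keeping $\hat w$ and $\hat\nu$ fixed. Let $(\xi,\nu')$ be the resulting variation of $(Z,\nu)$. It preserves the areas, so $\xi^\flat$ has zero mean, and $\xi^\flat=M^{-1}y+\cO(\eps)$. Thus $\Pi\Phi^{-1}\xi^\flat=\Gamma y$ for a matrix $\Gamma(\varphi)=M^{-1}+\cO(\eps)$.

Lemma~\ref{lem:expansion} gives $E'[\xi,\nu']=\cO(1)$. Differentiating \eqref{xexp} and using $E=\cO(\eps^2)$, we get
\[
\cP(M^{-1}E'[\xi,\nu'])=-M^{-1}U'(X_\eps)y+\cO(\eps).
\]
By \eqref{I2} and \eqref{flatapprox}, $\cL\xi^\flat$ is $\cO(1)$ and $\Pi\cL\xi^\flat=-M^{-1}U'(X_\eps)y+\cO(\eps)$. Now apply \eqref{averaged} to $\Phi^{-1}\xi^\flat$ and project on the slow modes. Since $\Phi=I+\cO(\eps)$, we find
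\[
\pw\Gamma+A\Gamma=-M^{-1}U'(X_\eps)+\cO(\eps).
\]
As $\Gamma=I+O(\kappa)$, Lemma~\ref{lem:dyson} yields $A=A_*+o(1)$.
\end{proof}

\subsection{The initial KAM data}

It remains to remove the dependence on $\varphi$ from $\nu_j$ and $\mu_p$. For a compact set $\Xi'\subset\Xi$, consider the \emph{narrow domain}
\[
\mathfrak D(s,\varrho,\Xi')=\{|\Imm\varphi|<\eps^3s,\quad|\Imm\theta|<s,\quad\dist(\lambda,\Xi')<\varrho\}.
\]
On this domain, matrices are measured in $|\cdot|_s$.

\begin{definition}\label{def:state}
A \emph{state of size $\delta$} on $\mathfrak D(s,\varrho,\Xi')$ consists of a normalized $Z$, a vector $\nu$, a symplectic matrix $\Phi$ and a block normal form $\cN$, all holomorphic on the domain, such that $\nu$ and $g$ are independent of $\varphi$ and
\[
\|E\|\le\delta^2,\qquad|\cR|_s\le\delta,\qquad\text{where }\cR:=\Phi^{-1}\cL\Phi-\pw-\cN .
\]
The state is \emph{admissible} if the following conditions hold.
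\begin{enumerate}[label=(H\arabic*)]
\item $Z$ has the form \eqref{ansatz}, with $z$ as in Proposition~\ref{prop:approx}. For each $(\varphi,\lambda)$, $w_j$ satisfies the assumption of Lemma~\ref{lem:analytic} with $c_0/2$ in place of $c_0$. The quantities $\nu$, $g$, $\Phi^{\pm1}$, $Z$ and the first derivatives of $Z$ are bounded by $\eps^{-3}$.
\item $A$ and $Y=\Pi\Phi^{-1}\bV$ satisfy \eqref{close}.
\item On $\{\dist(\lambda,\Xi')<\varrho/2\}$, the functions $\nu_j-\eps^{-2}\lambda_j$ and $g_p$ have Lipschitz constants at most $\eps^{-2}/100$.
\end{enumerate}
\end{definition}

\begin{theorem}[Initial block normal form]\label{thm:initial}
For every $m\ge1$ and small $\eps$, there is an admissible state of size $\eps^m$ on $\mathfrak D(\frac12,\eps^3,\Xi)$. All the inequalities in (H1)--(H3) hold with half of the allowed bounds. Its patches are those of Proposition~\ref{prop:approx}.
\end{theorem}

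\begin{proof}
Apply Propositions~\ref{prop:approx} and \ref{prop:averaging} with order $2m+3$. Let $\alpha_j$ and $\chi_p$ be the zero-average solutions of
\[
\pw\alpha_j=\nu_j-\langle\nu_j\rangle,\qquad\pw\chi_p=g_p-\langle g_p\rangle,
\]
with $\chi_p=0$ for slow $p$. On the wide domain, $\alpha=\cO(\eps^{-2})$, and $\diag(\chi_p)=\cO(\eps^{-1})$ in the matrix norm. These functions are real for real arguments. By Cauchy's estimate, their imaginary parts are $\cO(\eps)$ on the narrow domain.

Define
\[
\tilde Z_j(\varphi,\theta)=Z_j(\varphi,\theta+\alpha_j(\varphi)),\qquad\tilde\nu_j=\langle\nu_j\rangle,\qquad\Lambda=\diag(e^{\iu n\alpha_j}).
\]
The patches are unchanged, and $\tilde E_j(\varphi,\theta)=E_j(\varphi,\theta+\alpha_j)$. Moreover $\tilde\cL=\Lambda\cL\Lambda^{-1}$ and $\tilde\bV=\Lambda\bV$.

Next let $\Lambda'=\diag(e^{-\iu(\bar n\alpha_j+\chi_p)})$ and $\tilde\Phi=\Lambda\Phi\Lambda'$. Both $\Lambda$ and $\Lambda'$ are symplectic, and $\Lambda'$ is the identity on the slow modes. Hence
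\[
\tilde\Phi^{-1}\tilde\cL\tilde\Phi=\pw+A\oplus\diag(\iu\langle\mu_p\rangle)+\Lambda'^{-1}\cR\Lambda',
\]
where $\cR$ is the remainder in \eqref{averaged}. The matrices $A$ and $Y$ are unchanged, which gives (H2).

Conjugation by $\Lambda$ multiplies the entry $(p,q)$ by $e^{\iu(n\alpha_j-n'\alpha_k)}$. This factor is invariant under shifts along a ray, and its modulus is at most $e^{\cO(\eps)\dd(p,q)}$. By Lemma~\ref{lem:algebra}(ii), conjugation by $\Lambda$ is bounded after a small decrease of $s$. The matrix
\[
\Lambda\Lambda'=\diag(e^{\iu(\alpha_j\sgn n-\chi_p)})
\]
and its inverse have norm $\cO(\eps^{-1})$. Since $\tilde\Phi=(\Lambda\Phi\Lambda^{-1})(\Lambda\Lambda')$, we get $\tilde\Phi^{\pm1}=\cO(\eps^{-1})$. In the same way, $\Lambda'^{-1}\cR\Lambda'=\cO(\eps^{2m+1})$. This gives the size of the state and (H1).

Finally, $\tilde\nu_j-\eps^{-2}\lambda_j$ and $\langle g_p\rangle$ are $O(\kappa\eps^{-2})$ for $\dist(\lambda,\Xi)<\kappa^{1/2}$. By Cauchy's estimate, their Lipschitz constants on the smaller neighbourhood are $O(\kappa^{1/2}\eps^{-2})$. This proves (H3).
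\end{proof}

\section{The homological equations}\label{sec:hom}

\subsection{Parameters and Melnikov conditions}

The integer $m$ will be fixed in Section~\ref{sec:KAM}. For $k\ge0$ set
\[
\delta_k=\eps^{m(4/3)^k},\qquad\K_k=\eps^{-4}|\log\delta_k|^4,\qquad s_k=\frac14\Bigl(1+\frac1{k+1}\Bigr),
\]
\[
\varrho_0=\eps^3,\qquad\varrho_{k+1}=\K_k^{-2d-10},\qquad\Xi_0=\Xi,\qquad\mathfrak D_k=\mathfrak D(s_k,\varrho_k,\Xi_k).
\]
Note that $\varrho_{k+1}\le\varrho_k/2$. Suppose that an admissible state of size $\delta=\delta_k$ is given on $\mathfrak D_k$, and write $\K=\K_k$.

In one step we shrink the strips a bounded number of times, each time by a fixed fraction of the difference between $\mathfrak D_k$ and $\mathfrak D_{k+1}$. Since $s_k-s_{k+1}\ge c|\log\delta|^{-2}$, each Cauchy estimate costs a power of $\K$. Each truncation at order $\K$, in $\ell$, in $n$ or in $\dd(p,q)$, leaves a relative error at most
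\[
\K^C\exp\bigl(-c\,\eps^{-1}|\log\delta|^2\bigr)\le\delta^{10}.
\]
We write $f\lessapprox\beta$ if the norm of $f$, on the current domain, is at most $\K^C\beta$. \emph{The exponent $C$ depends only on $N$ and $\tau$}, and in particular not on $m$ or $k$. Constants and fixed powers of $\eps^{-1}$ are absorbed in this notation when $\eps$ is small.

Let $\Xi_{k+1}$ be the set of $\lambda\in\Xi_k$ such that, for all $|\ell|\le\K$,
\begin{align}
|\omega\cdot\ell+\nu_jn|&\ge2\K^{-d-2},&&0<|n|\le\K,\label{M0}\\
|\omega\cdot\ell+\mu_p|&\ge2\K^{-2d-7},&&p\text{ fast},\ |p|\le2\K,\label{M1}\\
|\omega\cdot\ell+\mu_p-\mu_q|&\ge2\K^{-2d-7},&&p,q\text{ fast},\ 0<\dd(p,q)\le\K,\ |p|\le\K^{d+5}.\label{M2}
\end{align}

\begin{lemma}\label{lem:melnikov}
For $\dist(\lambda,\Xi_{k+1})<\varrho_{k+1}$, the inequalities \eqref{M0}--\eqref{M2} hold without the factor $2$, and \eqref{M2} holds with no restriction on $|p|$.
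\end{lemma}

\begin{proof}
By (H3), the listed divisors have Lipschitz constants at most $C\eps^{-2}\K\le\K^2$. So they vary by at most $\K^{-2d-8}$ within distance $\varrho_{k+1}$. If $|p|>\K^{d+5}$ and $\dd(p,q)\le\K$, then $p$ and $q$ lie on the same ray, and
\[
\mu_p-\mu_q=\nu_j(n-n')+g_p-g_q .
\]
By \eqref{norm} and (H1), $|g_p-g_q|\le C\eps^{-3}\K^{-d-5}\le\K^{-d-4}$. The claim then follows from \eqref{M0}.
\end{proof}

\subsection{Solution of the homological equations}

Let $[\cR]$ be the sum of the whole slow block of $\cR$ and of the $\varphi$-averages of its fast diagonal entries. It is Hamiltonian.

\begin{theorem}\label{thm:hom}
For $\dist(\lambda,\Xi_{k+1})<\varrho_{k+1}$ the following objects exist, and they are holomorphic in $\lambda$.
\begin{enumerate}
\item A function $\rho$ with zero mean in $\theta$ such that $\rho\lessapprox\delta^2$ and $\cL\rho+E^\flat\lessapprox\delta^3$.
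\item A Hamiltonian matrix $S\lessapprox\delta$ such that $[\pw+\cN,S]+\cR-[\cR]\lessapprox\delta^2$.
\item For each scalar function $f\lessapprox\delta^2$ and each $j$, a function $\alpha$ and a number $\nu'$, both $\lessapprox\delta^2$, such that $D_j\alpha+\nu'-f\lessapprox\delta^3$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{The approximate kernel.} Write $\Phi^{-1}\bV=Y+Y^{\rm f}$, where $Y^{\rm f}$ is the fast part. By \eqref{I3} and (H1), $\cL\bV\lessapprox\delta^2$. Therefore
\[
(\pw+\cN)(Y+Y^{\rm f})\lessapprox\delta .
\]
By \eqref{M1}, the modes of $Y^{\rm f}$ with $|\ell|,|p|\le\K$ are $\lessapprox\delta$. The remaining modes form a truncation tail. Thus
\begin{equation}\label{Yfast}
Y^{\rm f}\lessapprox\delta,\qquad(\pw+A)Y\lessapprox\delta .
\end{equation}
The matrix $\Phi$ is symplectic, and the slow and fast subspaces are $\sigma$-orthogonal. So \eqref{I4} gives
\begin{equation}\label{isotropy}
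\langle\sigma_0(Y,Y)\rangle=-\langle\sigma(Y^{\rm f},Y^{\rm f})\rangle\lessapprox\delta^2 .
\end{equation}
Hence Lemma~\ref{lem:slow} applies with $\beta\lessapprox\delta$.

\smallskip\noindent\emph{Proof of (i).} Let $h=\Phi^{-1}E^\flat$, so that $h\lessapprox\delta^2$. By \eqref{I4} and \eqref{Yfast},
\[
\langle\sigma_0(Y,\Pi h)\rangle=-\langle\sigma(Y^{\rm f},h)\rangle\lessapprox\delta^3 .
\]
We solve the slow part of $(\pw+\cN)y=-h$ by Lemma~\ref{lem:slow}(i). We solve the fast part, for $|\ell|,|p|\le\K$, by dividing by the divisors \eqref{M1}. Then $y\lessapprox\delta^2$ and $(\pw+\cN)y+h\lessapprox\delta^3$. Since $\cR y\lessapprox\delta^3$, we may take $\rho=\Phi y$.

\smallskip\noindent\emph{Proof of (ii).} We set to zero the slow block of $S$ and all its entries with $\dd(p,q)>\K$. For fast $p,q$ with $\dd(p,q)\le\K$, the nonzero Fourier coefficients are
\[
S_{pq}(\ell)=-\frac{\cR_{pq}(\ell)}{\iu(\omega\cdot\ell+\mu_p-\mu_q)},\qquad|\ell|\le\K,\quad(\ell,p)\ne(0,q).
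\]
The divisors are bounded from below by Lemma~\ref{lem:melnikov} when $p\ne q$, and by the Diophantine condition when $p=q$. They are invariant under $(p,q)\mapsto(-q,-p)$, so this part of $S$ is Hamiltonian.

For fast $q$ with $|q|\le\K-1$, the slow part $S_{\bullet q}$ of the $q$-th column must satisfy
\[
(\pw-\iu\mu_q+A)S_{\bullet q}=-\cR_{\bullet q}.
\]
We solve this by Lemma~\ref{lem:slow}(ii), with a relative error $\lessapprox\delta$. The other slow--fast entries are set to zero, and the corresponding entries of $\cR$ belong to a truncation tail. We then define the fast--slow block by $S=S^\dagger$. The involution \eqref{involution} fixes $\cR$ and commutes with $[\pw+\cN,\cdot]$. Hence that block solves its own equation with the same accuracy, up to a factor $\K$.

The first bound in \eqref{norm} for $S$ is now clear. For $|p|\le2\K$, the second follows from the first at the cost of a factor $4\K$. For $|p|>2\K$, only fast entries on the ray of $p$ occur. Under $(p,q)\mapsto(p^l,q^l)$ their divisor changes by
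\[
(g_{p^l}-g_p)-(g_{q^l}-g_q)=O(\eps^{-3}/|p|).
\]
Together with the second bound in \eqref{norm} for $\cR$, this gives $S\lessapprox\delta$. The error in the equation consists of the truncation tails and of the errors in the two mixed blocks. It is $\lessapprox\delta^2$.

\smallskip\noindent\emph{Proof of (iii).} Let $\nu'$ be the mean of $f$ over $\T^{d+1}$. For the other modes with $|\ell|,|n|\le\K$, divide by $\iu(\omega\cdot\ell+\nu_jn)$. Use \eqref{M0} if $n\ne0$, and the Diophantine condition if $n=0$.
\end{proof}

\section{Measure estimates}\label{sec:measure}

\begin{proposition}\label{prop:measure}
For an admissible state on $\mathfrak D_k$, the set $\Xi_{k+1}$ is compact and
\[
|\Xi_k\setminus\Xi_{k+1}|\le C\eps^2\K_k^{-1}.
\]
\end{proposition}

\begin{proof}
The conditions are closed, so $\Xi_{k+1}$ is compact. By (H3), each divisor in \eqref{M0}--\eqref{M2} has the form
\[
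\omega\cdot\ell+\eps^{-2}\,\mathbf c\cdot\lambda+f(\lambda),
\]
where $\mathbf c\in\Z^N$ has at most two nonzero components and $f$ has Lipschitz constant at most $\frac12\eps^{-2}|\mathbf c|_\infty$. We have $\mathbf c\ne0$, because $n\mapsto\bar n$ is injective and nonzero on the fast modes of each ring.

Choose $j$ with $|\mathbf c_j|=|\mathbf c|_\infty$. If two points of $\Xi_k$ differ only in the coordinate $\lambda_j$, the corresponding values of the divisor differ by at least $\frac12\eps^{-2}$ times their distance. By Fubini's theorem, the set where the divisor is smaller than $\gamma$ in modulus has measure at most $C\eps^2\gamma$. There are at most $C\K^{d+1}$ conditions \eqref{M0}, and at most $C\K^{2d+6}$ conditions \eqref{M1}--\eqref{M2}. Summing over them proves the claim.
\end{proof}

\section{The KAM iteration}\label{sec:KAM}

\subsection{The KAM step}

\begin{lemma}\label{lem:step}
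There is $m$, depending only on $N$ and $\tau$, such that for small $\eps$ the following holds for every $k$. From an admissible state of size $\delta_k$ on $\mathfrak D_k$ one obtains a state of size $\delta_{k+1}$ on $\mathfrak D_{k+1}$, with the same centres $z$. The increments of $w$, $\nu$, $\Phi^{\pm1}$, $A$, $g$ and $Y$, and their derivatives up to order two in the angles on which they depend, are bounded by $\delta_k^{1/2}$. So are the Lipschitz constants of the increments of $\nu$ and $g$ on $\{\dist(\lambda,\Xi_{k+1})<\varrho_{k+1}/2\}$.
\end{lemma}

\begin{proof}
By (H1), Lemma~\ref{lem:analytic} and Cauchy's estimates, the first two differentials of $E$ near the given state are $\lessapprox1$. The same is true of the differentials of the kernels in \eqref{L}.

\smallskip\noindent\emph{The new curves.} Put $\mathsf t=\eps_j^{-1}\pt Z$. By (H1), $\mathsf t\cdot\mathsf t$ is close to $1$, so we may define $\mathsf n=-J\mathsf t/(\mathsf t\cdot\mathsf t)$. Every vector field along the curves decomposes as
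\[
\xi=\xi^\flat\,\mathsf n+\frac{\xi\cdot\mathsf t}{\mathsf t\cdot\mathsf t}\,\mathsf t .
\]
Let $\rho$ be given by Theorem~\ref{thm:hom}(i). By \eqref{I2}, the normal component of $E+E'[\rho\,\mathsf n,0]$ is $\lessapprox\delta^3$. Write its tangential part as $-f\,\pt Z$, where $f\lessapprox\delta^2$. Let $(\alpha,\nu')$ be given by Theorem~\ref{thm:hom}(iii) for this $f$, and put
\[
\xi=\rho\,\mathsf n+\alpha\,\pt Z .
\]
By \eqref{I1}, $E+E'[\xi,\nu']\lessapprox\delta^3$. Since $\xi,\nu'\lessapprox\delta^2$, Taylor's formula gives $E(Z+\xi,\nu+\nu')\lessapprox\delta^3$.

The function $\xi^\flat=\rho$ has zero mean. So the area of the $j$-th patch changes only by $\frac12\int\xi_j\wedge\pt\xi_j\,d\theta\lessapprox\delta^4$. A dilation about $z_j(\varphi)$ restores it, and it changes $E$ by a quantity $\lessapprox\delta^4$. This defines a normalized $Z_+$ and $\nu_+=\nu+\nu'$, with
\[
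Z_+-Z\lessapprox\delta^2,\qquad E_+\lessapprox\delta^3 .
\]

\smallskip\noindent\emph{The new frame.} Let $S$ be given by Theorem~\ref{thm:hom}(ii), and put $\Phi_+=\Phi e^S$. This matrix is symplectic, and
\[
\Phi_+^{-1}\cL\Phi_+=\pw+\cN+\int_0^1e^{-tS}[\pw+\cN,S]e^{tS}\,dt+e^{-S}\cR e^S .
\]
By Lemma~\ref{lem:algebra}(i), the right-hand side equals $\pw+\cN+[\cR]$ up to a matrix $\lessapprox\delta^2$.

By Lemmas~\ref{lem:analytic} and \ref{lem:algebra}(iii), the operator $\cL_+$ associated with $(Z_+,\nu_+)$ satisfies
\[
\cL_+-\cL-\cD_{\nu'}\lessapprox\delta^2 .
\]
The commutator $[\cD_{\nu'},\Phi_+]$ is obtained by multiplying the entries of $\Phi_+$ by $\iu(\nu_j'\bar n-\nu_k'\bar n')$. This factor is invariant under shifts along a ray, and it is bounded by $|\nu'|\,\dd(p,q)$. So the commutator is $\lessapprox\delta^2$, by Lemma~\ref{lem:algebra}(ii). Setting
\[
\cN_+=\cN+[\cR]+\cD_{\nu'},
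\]
we obtain a block normal form with $\nu_+$ and $g_+$ independent of $\varphi$, and $\cR_+\lessapprox\delta^2$.

\smallskip\noindent\emph{Choice of $m$.} All the increments listed in the statement are $\lessapprox\delta$. By Cauchy's estimates, so are their derivatives and their Lipschitz constants. Let $C$ be the largest exponent hidden in the symbols $\lessapprox$ of this step, and fix $m\ge80C$. Since $\delta\le\eps^m$, we have $\eps^{-4C}\le\delta^{-1/20}$. Hence $\K^C\le\delta^{-1/10}$ for all $k$ when $\eps$ is small. Therefore
\[
\|E_+\|\le\delta^{29/10}\le\delta_{k+1}^2,\qquad|\cR_+|\le\delta^{19/10}\le\delta_{k+1},
\]
and the increments are at most $\delta^{1/2}$.
\end{proof}

\subsection{Convergence}

\begin{theorem}\label{thm:KAM}
For small $\eps$ there is a compact set $\Xi_\eps\subset\Xi$ with $|\Xi\setminus\Xi_\eps|\le\eps^6$ and the following property. For each $\lambda\in\Xi_\eps$ there are a normalized real analytic $Z$, a vector $\nu\in\R^N$, a symplectic matrix $\Phi(\varphi)$ and a block normal form $\cN$ with constant real $\mu_p$, such that
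\[
E(Z,\nu)=0,\qquad\Phi^{-1}\cL\Phi=\pw+\cN .
\]
The curves differ from those of Theorem~\ref{thm:initial} by at most $\eps^{10}$ in $C^2(\T^{d+1})$. The slow block $A$ satisfies the assumptions of Lemma~\ref{lem:slow} with $\beta=0$.
\end{theorem}

\begin{proof}
Take $m\ge80$ as in Lemma~\ref{lem:step}, and start from Theorem~\ref{thm:initial}. Since $\sum_k\delta_k^{1/2}\le2\eps^{m/2}$, conditions (H1)--(H3) persist at every step. Hence Lemma~\ref{lem:step} can be iterated indefinitely. Put $\Xi_\eps=\bigcap_k\Xi_k$. By Proposition~\ref{prop:measure},
\[
|\Xi\setminus\Xi_\eps|\le C\eps^2\sum_k\K_k^{-1}\le C\eps^6|\log\eps|^{-4}\le\eps^6 .
\]
For $\lambda\in\Xi_\eps$, the states converge uniformly on $|\Imm\varphi|<\eps^3/4$, $|\Imm\theta|<1/4$, while $E$ and $\cR$ tend to zero. The last assertion follows by passing to the limit in \eqref{Yfast} and \eqref{isotropy}.
\end{proof}

\section{The thin-core results}\label{sec:results}

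\subsection{Proof of Theorem \ref{thm:main}}

Let $\lambda\in\Xi_\eps$, and let $Z$ be given by Theorem~\ref{thm:KAM}. Each $w_j(\varphi,\cdot)$ is $C^1$-close to a rotated unit circle. So $Z_j(\varphi,\cdot)$ bounds an analytic Jordan domain $P_j(\varphi)$ of diameter $O(\eps)$. Let $\Omega_j(\varphi)$ be the image of $P_j(\varphi)$ under the map
\[
(x_1,x_2)\mapsto(x_1,r-R)=\bigl(x_1,\;R(b(x)-1)\bigr),
\]
which differs from the identity by $O(\kappa)$ on bounded sets. As explained after \eqref{E}, the function \eqref{solution} solves \eqref{euler}. The circulation of each ring is $2\eps_j^{-2}|P_j|=2\pi$.

By Proposition~\ref{prop:approx} and Theorem~\ref{thm:KAM},
\begin{equation}\label{sharp}
\sup_{\varphi\in\T^d}\ \sup_{x\in P_j(\varphi)}|x-X_{\eps,j}(\varphi)|=\cO(\eps).
\end{equation}
The three tori $Z$, $X_\eps$ and $X_0$ carry the same frequency $\omega$, in the same moving frame. We may therefore evaluate \eqref{sharp} and the estimate of Lemma~\ref{lem:dyson} at $\varphi=\varphi_0+\omega t$. This gives \eqref{uniform} for all $t\in\R$, and it shows that the domains are disjoint. The map sending $\varphi$ to the centroids of the $P_j(\varphi)$ is $C^1$-close to the embedding $X_0$, so it is injective.

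Finally, by \eqref{I2} with $\partial_t$ in place of $\pw$, an infinitesimal normal displacement $\rho(t,\theta)$ of the boundaries evolves according to
\[
\partial_t\rho+(\cL-\pw)\big|_{\varphi=\varphi_0+\omega t}\,\rho=0 .
\]
It preserves the volumes of the rings exactly when it has zero mean in $\theta$. By \eqref{norm} and Schur's test, $\Phi^{\pm1}(\varphi)$ is bounded on every Sobolev space, uniformly in $\varphi$. In the variable $y=\Phi^{-1}\rho$, the fast modes satisfy $\dot y_p=-\iu\mu_py_p$ with $\mu_p\in\R$. The slow modes grow at most linearly, by Lemma~\ref{lem:slow}(iii). This proves the linear stability. \qed

\begin{remark}
Estimate \eqref{sharp} is much stronger than \eqref{uniform}. The rings stay within $\eps|\log\eps|^C$ of a solution of Dyson's model \eqref{dyson} for all times. The logarithmic rate in \eqref{uniform} comes from the comparison between that model and \eqref{limit}.
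\end{remark}

\subsection{Proof of Theorem \ref{thm:limit}}

The first assertion is Proposition~\ref{prop:tori}. The set of $\lambda$ with pairwise irrational ratios has full measure. Up to a null set, it is a countable union of compact sets $\Xi$, so it suffices to consider one of them. By Fatou's lemma,
\[
\Bigl|\Xi\setminus\limsup_n\Xi_{\eps^{(n)}}\Bigr|\le\liminf_n\bigl|\Xi\setminus\Xi_{\eps^{(n)}}\bigr|=0 .
\]
Thus almost every $\lambda\in\Xi$ belongs to infinitely many of the sets $\Xi_{\eps^{(n)}}$. If $\sum_n(\eps^{(n)})^6<\infty$, the Borel--Cantelli lemma shows that almost every $\lambda$ belongs to all but finitely many of them. The solution $X(t)$ does not depend on $n$, so \eqref{uniform} gives the uniform convergence. \qed

\appendix
\section{Technical results}

\subsection{Proof of Lemma \ref{lem:algebra}}

(i) Every sphere of the metric $\dd$ has at most $2N+1$ points. For any index $o$, one of $\dd(p,o)$ and $\dd(o,q)$ is at least $\dd(p,q)/2$. Hence
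\[
\sum_o\mathsf u_i(p,o)\,\mathsf u_i(o,q)\le C\,\mathsf u_i(p,q),\qquad i=2,3 .
\]
This gives the first bound in \eqref{norm} for $BB'$. For the second, write
\begin{align*}
(BB')_{p^lq^l}-(BB')_{pq}={}&\sum_o(B_{p^lo^l}-B_{po})B'_{o^lq^l}+\sum_oB_{po}(B'_{o^lq^l}-B'_{oq})\\
&+\sum_{|o|\le l}B_{p^lo}B'_{oq^l}.
\end{align*}
Shifts do not decrease distances. In the second sum we use $|o|^{-1}\le(1+\dd(p,o))/|p|$. In the third sum $\dd(p^l,o)\ge|p|$, so $\mathsf u_3(p^l,o)\le\mathsf u_2(p^l,o)/|p|$. Each sum is therefore at most $C|B|_s|B'|_s\,\mathsf u_2(p,q)/|p|$. The estimate on $B\rho$ follows from $|\rho_q|\le e^{-s|q|}\|\rho\|_s$ and $|p|\le|q|+\dd(p,q)$.

\smallskip
(ii) The first bound in \eqref{norm} is immediate, and so is the second when $p,q$ lie on the same ray. On different rays, the second bound follows from the first.

\smallskip
(iii) Expand the kernels in the monomials $e^{\iu(h\theta+h'\theta')}$, whose coefficients decay like $e^{-s(|h|+|h'|)}$. A monomial of $\mathsf k$ produces a single entry, with $(n,n')=(h,-h')$. It has modulus $2\pi|h|$, and $\dd(p,q)\le|h|+|h'|$.

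By \eqref{logsin}, a monomial of $\mathsf a$ produces the entries
\[
-\pi\iu\,\frac{n}{|n-h|},\qquad n=n'+h+h',\quad n\ne h .
\]
For these entries $\dd(p,q)=|h+h'|$. They are bounded by $\pi(1+|h|)$. They differ from $-\pi\iu\sgn n$ by at most $C(1+|h|)^2/|n|$, and so does the zero entry at $n=h$.

In both cases, the norm $|\cdot|_{s-\varsigma}$ of the contribution of one monomial is at most
\[
C(1+|h|+|h'|)^Ce^{(s-\varsigma)(|h|+|h'|)} .
\]
Summing over $h,h'$ proves the claim. \qed

\subsection{Kolmogorov tori of the limiting system}

Quasi-periodic motions of any number of planar point vortices were found by Khanin \cite{Kha}. We include a short proof, since we need the twist condition and the presence of the shear.

\begin{proposition}\label{prop:tori}
For every $N\ge2$, a subset of $\cM_N$ of positive measure is filled by Kolmogorov tori of \eqref{limit} on which each difference $X_j(t)-X_k(t)$, $j\neq k$, winds around the origin at a nonzero mean rate.
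\end{proposition}

\begin{proof}
We first show by induction that the Hamiltonian $h_N=\sum_{j<k}\log|X_j-X_k|$ has a rotation-invariant Kolmogorov torus in $\cM_N$. For $N=2$ it equals $\frac12\log I+\mathrm{const}$ in action-angle variables, and the claim is clear.

For the inductive step, use the symplectic coordinates $(X',\zeta)\in\cM_N\times\R^2$ on $\cM_{N+1}$ given by
\[
X_j=X_j'-\frac{\zeta}{\sqrt{N(N+1)}}\quad(j\le N),\qquad X_{N+1}=\sqrt{\frac N{N+1}}\;\zeta .
\]
Let $\phi$ be the argument of $\zeta$, let $x$ be the configuration $X'$ rotated by $-\phi$, and let $L=\frac12(|\zeta|^2+|X'|^2)$. Then $(x,\phi,L)$ are symplectic coordinates, and
\begin{align*}
h_{N+1}&=h_N(x)+\sum_{j\le N}\log\Bigl|\sqrt{\tfrac{N+1}N(2L-|x|^2)}\;\eo-x_j\Bigr|\\
&=\tfrac N2\log L+\mathrm{const}+h(x;L^{-1/2}).
\end{align*}
Here $h(x;\mathsf p)$ is analytic near $\mathsf p=0$, and $h(\cdot;0)=h_N$. For large $L$, Theorem~\ref{thm:kol}(i) gives a Kolmogorov torus $x(\varphi;L)$ whose frequency $\omega$ does not depend on $L$.

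The mean of $\dot\phi=\partial_Lh_{N+1}$ on this torus is $\omega_*(L)=N/(2L)+O(L^{-3/2})$. It is analytic in $L^{-1/2}$, so $\omega_*'(L)\ne0$ for large $L$. Hence $\tilde\omega=(\omega,\omega_*(L))$ is Diophantine for almost every large $L$. Integrating the equation for $\phi$, we obtain an invariant torus
\[
\mathcal X(\varphi,\phi_0;L)=\bigl(x(\varphi;L),\;\phi_0+\chi(\varphi;L),\;L\bigr)
\]
with frequency $\tilde\omega$. It is invariant under rotations.

We check condition (iii) of Definition~\ref{def:kol}. Let $y=(y^x,y^\phi,y^L)$ solve the linearized equation on $\T^{d+1}$. Then $y^L$ is constant. Differentiating the invariance equation in $L$ shows that $\tilde y=y-y^L\partial_L\mathcal X$ solves the linearized equation with right-hand side $(0,y^L\omega_*'(L),0)$, and $\tilde y^L=0$. So $\tilde y^x$ solves \eqref{kolin}, with $\partial_{\tilde\omega}$ in place of $\pw$. Since $\tilde\omega$ is nonresonant and $\det\langle\mathsf Q\rangle\ne0$, $\tilde y^x$ is a linear combination of the $\partial_ax$. After subtracting the same combination of the $\partial_a\mathcal X$, we are left with
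\[
\partial_{\tilde\omega}\tilde y^\phi=y^L\omega_*'(L).
\]
Thus $y^L=0$ and $\tilde y^\phi$ is constant. This completes the induction.

Now observe that
\[
H_0(\mathsf p X)=h_N(X)+\frac{\mathsf p^2}4\sum_jX_{j,2}^2+\mathrm{const}.
\]
A dilation changes the symplectic form only by a constant factor, which amounts to a rescaling of time. By Theorem~\ref{thm:kol}(i), $H_0$ has a Kolmogorov torus for small $\mathsf p>0$. By Theorem~\ref{thm:kol}(ii), the nearby Kolmogorov tori fill a set of positive measure.

On the torus of $h_N$, each $X_j-X_k$ winds once around the origin along the loop of rigid rotations. So the map $X_j-X_k:\T^d\to\R^2\setminus\{0\}$ has a nonzero homotopy class $\ell_{jk}\in\Z^d$, and the same holds on all nearby tori. The argument of $X_j(t)-X_k(t)$ is then $(\omega\cdot\ell_{jk})\,t+O(1)$, and $\omega\cdot\ell_{jk}\ne0$.
\end{proof}

\end{document}
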